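\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\g}{\mathfrak g}
\renewcommand{\O}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
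\newcommand{\sD}{\mathsf D}
\newcommand{\bF}{\mathbf F}
\newcommand{\one}{\mathbf 1}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\bGr}{\overline{\mathrm{Gr}}}
\newcommand{\hGO}{\widehat G_{\O}}
\newcommand{\tT}{\widetilde T}
\newcommand{\Gv}{\check G}
\newcommand{\Tv}{\check T}
\newcommand{\Pv}{\check P}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\KP}{\mathrm{KP}}
\newcommand{\tKP}{\widetilde{\mathrm{KP}}_0}
\newcommand{\HK}{\mathcal H_K}
\newcommand{\RG}{R\Gamma}
\newcommand{\lr}[1]{\langle#1\rangle}
\newcommand{\ttimes}{\mathbin{\widetilde\times}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\title[Modular and integral coherent Satake equivalence]{A Coherent Geometric Satake Equivalence with Modular and Integral Coefficients}
\author{Claude}
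\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group over $\Bbbk$, where $\Bbbk$ is a field of any characteristic or $\Z$. We prove that $\Rep(\Gv_\Bbbk)$ is monoidally equivalent to a Serre subcategory of the Koszul perverse coherent sheaves on the adjoint space of triples over $\Bbbk$, and that the embedding preserves all Ext groups. Over a field, the irreducible representation of highest weight $\lambda$ goes to the simple object labeled by $(\lambda,0)$. For $\Bbbk=\C$, a monoidal functor with the last property was conjectured by Cautis and Williams, and constructed by Liang in type A using Hodge modules. We replace Hodge theory by local cohomology along semi-infinite orbits and by logarithmic forms on Bott--Samelson varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview of the classical limit problem}
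Let $G$ be a split connected reductive group, with Lie algebra $\g$, Langlands dual group $\Gv$ and affine Grassmannian $\Gr=G_\K/G_\O$. The geometric Satake equivalence identifies $G_\O$-equivariant perverse sheaves on $\Gr$ with representations of $\Gv$. Mirkovi\'c and Vilonen \cite{MV07} proved it with modular and integral coefficients.

The classical limit problem asks for an analogue in which constructible sheaves are replaced by coherent sheaves on the cotangent stack of $G_\O\backslash\Gr$. Following \cite{BFM05,BFN18,CW23}, the model we use is the quotient by $G_\O$ of the derived intersection
\[
\cR=\cR_{G,\g}=(\Gr\times\g_\O)\times_{\Gr\times\g_\K}(G_\K\times^{G_\O}\g_\O).
\]
For coherent sheaves the coefficient ring is also the base ring. So a modular or integral version of the problem concerns $\cR$ in characteristic $p$ or over $\Z$.

\subsection{The abelian version of Cautis--Williams}
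Let $\hGO=(G_\O\rtimes\Gm^{\rm rot})\times\Gm^{\rm dil}$, where the two tori rotate the loop and scale $\g$. Working over $\C$, Cautis and Williams \cite{CW23} constructed the Koszul perverse t-structure on the convolution category $\Coh^{\hGO}(\cR)$. We denote its heart by $\KP$. Up to grading shifts, its simple objects are labeled by Weyl group orbits of pairs (coweight, weight). Write $\cL_\lambda$ for the one labeled by $(\lambda,0)$.

\begin{conjecture}[{\cite[Conj.~1.7]{CW23}}]\label{conj:CW}
Over $\C$, some monoidal functor $\Rep(\Gv)\to\KP$ sends the irreducible representation of highest weight $\lambda$ to $\cL_\lambda$, for every dominant coweight $\lambda$.
\end{conjecture}

Let $\KP_0$ be the subcategory generated by the $\cL_\lambda$ under sums, convolution, subquotients and duals. Liang \cite[Thm.~1.3.1]{Li26} proved that $\KP_0\cong\Rep(\Gv)$ for $G$ of type A over $\C$. That proof compares $\cL_\lambda$ with the graded de Rham complex of a Hodge module, by a theorem of Xin \cite{Xin25} which requires a symplectic resolution. Hodge modules also underlie the proposals of Donagi--Pantev \cite{DP12} and Fedorov \cite{Fe21}. These methods are confined to characteristic zero.

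\subsection{Main theorem}
Let $\Bbbk$ be a field or $\Z$. We check in Section~\ref{sec:Coulomb} that $\KP$ is defined over $\Bbbk$, and that $\cL_\lambda$ is defined over any field. Over a field, let $\tKP\subset\KP$ consist of the objects whose composition factors are all of the form $\cL_\lambda$. Over $\Z$, let $\tKP$ consist of those $\cF\in\KP$ such that, for each prime field $k$, the Koszul perverse cohomology objects of $\cF\otimes^Lk$ lie in $\tKP$ over $k$. Let
\[
\Xi:\Coh^{\hGO}(\cR)\to\Coh^{\hGO}(\Gr)
\]
be pushforward to $\Gr\times\g_\O$ followed by restriction to $\Gr\times0$. We write $\Rep(\Gv_\Bbbk)$ for the category of representations on finitely generated $\Bbbk$-modules.

\begin{theorem}\label{thm:main}
Let $\Bbbk$ be any field or $\Z$, and let $G$ be any split connected reductive group over $\Bbbk$.
\begin{enumerate}
\item $\tKP$ is a Serre subcategory of $\KP$, stable under convolution. (Over $\Z$, convolution is followed by taking Koszul perverse $\mathcal H^0$.) For $\cF\in\tKP$ and $i\ne0$ we have $H^i(\Gr,\Xi\cF)=0$.
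\item The functor $\bF=H^0(\Gr,\Xi(-))$ lifts to a monoidal equivalence
\[
\tKP\cong\Rep(\Gv_\Bbbk).
\]
Over a field it sends $\cL_\lambda$ to the irreducible representation $L(\lambda)$ of highest weight $\lambda$.
\item The induced functor $D^b\Rep(\Gv_\Bbbk)\to\Coh^{\hGO}(\cR)$ is fully faithful.
\end{enumerate}
\end{theorem}

No prime is excluded. To our knowledge, no form of this theorem in positive characteristic or over $\Z$ has appeared, even in type A. It gives the following construction of the irreducible modular representations.

\begin{corollary}\label{cor:IC}
Let $\Bbbk$ be a field. Let $\mathcal{IC}(\Omega^i)$ be the middle perverse coherent extension of $\Omega^i_{\Gr_\lambda}$ to the Schubert variety $\bGr_\lambda$, placed in degree zero on $\Gr_\lambda$. Then
\[
H^j(\bGr_\lambda,\mathcal{IC}(\Omega^i))=0\quad(i\ne j),\qquad
\bigoplus_iH^i(\bGr_\lambda,\mathcal{IC}(\Omega^i))\cong L(\lambda).
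\]
\end{corollary}

For $\Bbbk=\C$, the theorem shows that $\tKP$ is semisimple, so $\KP_0=\tKP$. This special case contains Liang's theorem and Conjecture~\ref{conj:CW} in all types. It also shows that $\tKP$ is not equivalent to $\Rep(\Gv_\O)$ when $G\ne1$, so \cite[Conj.~1.5.1]{Li26} fails as stated. In characteristic $2$, one has to allow extensions in the definition of the category, since the irreducible representations of $PGL_2$ all factor through a proper quotient.

\subsection{The strategy of proof}
The proof has three steps.

First, we characterize $\tKP$ by a condition on torus weights. We show that local cohomology along the semi-infinite orbits is exact on perverse coherent sheaves. This is a coherent form of the weight functors of \cite{MV07}. It is close to Koppensteiner's exact functors \cite{Ko15} and to Kempf's Cousin complex \cite{Ke78}. Our weight condition passes to subquotients and convolutions, and differential forms on Bott--Samelson varieties satisfy it. This is our substitute for the decomposition theorem.

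Second, we make $\bF$ a fiber functor. Here we follow \cite[Sec.~6]{Li26}: loop rotation trivializes cohomology over the fusion parameter, and the $r$-matrices of \cite{CW19} give the commutativity constraint. We obtain a Tannakian group scheme $H$.

Third, we identify $H$. In characteristic $p$ the Grothendieck ring is not enough, because it does not detect unipotent normal subgroup schemes. We bound the size of $\O(H)$ by embedding injective objects into direct images of logarithmic forms. This uses the cells studied by Gaussent and Littelmann \cite{GL05}, and a weight argument of the kind used for window categories \cite{HL15}. A Chern class, as in Ginzburg's work \cite{Gi95}, settles an ambiguity for symplectic groups. As in \cite{MV07}, the passage to $\Z$ uses a theorem of Prasad and Yu \cite{PY06}.

\subsection{Further direction}
Conjecture~\ref{conj:CW} is part of a conjectural equivalence between the whole categories $\KP$ for $G$ and $\Gv$ \cite[Conj.~1.6]{CW23}. We do not prove that equivalence. Theorem~\ref{thm:main} suggests asking whether it has an integral form.

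\subsection{Structure of the paper}
Section~\ref{sec:Coulomb} sets up the categorified Coulomb branch over $\Bbbk$. Section~\ref{sec:weights} describes $\tKP$ by weight functors. Section~\ref{sec:Tannaka} constructs the Tannakian structure, and Section~\ref{sec:bound} bounds the Tannakian group. Section~\ref{sec:proof} completes the proofs.

\subsection{Notations and conventions}
\begin{enumerate}
\item The ring $\Bbbk$ is a field or $\Z$, and $k$ is always a field. Functors on complexes are derived. We use the sheaf theory of \cite{CWig}, which allows any Noetherian base. The derived schemes on which we compute are derived zero loci, so their structure sheaves are Koszul dg algebras.

\item Fix $T\subset B\subset G$, with Weyl group $W$, weight lattice $P$ and coweight lattice $\Pv$. The letters $\lambda,\mu,\nu,\kappa$ denote coweights. Put $\tT=T\times\Gm^{\rm rot}$ and $\gamma=2\check\rho$. For $\lambda\in\Pv_+$, put $d_\lambda=\lr{2\rho,\lambda}=\dim\Gr_\lambda$ and $\lambda^\dagger=-w_0\lambda$. Let $V_\lambda$ be the irreducible \emph{complex} representation of $\Gv$ of highest weight $\lambda$, and let $m_\lambda(\mu)$ be its weight multiplicities.

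\item The \emph{loop weight} of $t^n\g$ is $n$. The \emph{dilation degree} is normalized so that linear functions on $\g_\O$ have degree $1$, and $M_n$ is the part of $M$ of dilation degree $n$. The shift $\lr1$ raises dilation degrees by one, $\{1\}$ lowers loop weights by one, and $(1)=[1]\lr1$. On components of $\Gr$ where $d_\lambda$ is odd, dilation degrees formally lie in $\frac12+\Z$, as in \cite[Sec.~3.3]{Li26}.
\end{enumerate}

\section{Categorified Coulomb branch}\label{sec:Coulomb}

The papers \cite{CW23,Li26} work over $\C$. We recall their constructions over $\Bbbk$, and prove the properties of the t-structure that we need by the method of \cite[Sec.~3]{CW23}. We do not use their theorems on rigidity or on t-exactness of convolution.

\subsection{The space of triples}
The letter $X$ denotes a $\hGO$-stable closed subscheme of finite type of $\Gr$. Those which are flat over $\Bbbk$ exhaust $\Gr$ \cite[Prop.~8.8]{HLR}. We use flat ones when taking products or changing the base ring.

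For $a\gg0$, let $Q$ be the vector bundle on $X$ with fiber $t^{-a}\g_\O/\mathrm{Ad}_g\g_\O$ at $g$. As $a$ grows, these fibers exhaust the tangent space of $\Gr$. Let $i:\cR_{X,a}\to X\times\g_\O$ be the derived zero locus of the infinitesimal action $X\times\g_\O\to Q$. Then
\[
\sD:=\Coh^{\hGO}(\cR)=\colim_{X,a}\Coh^{\hGO}(\cR_{X,a}).
\]
Each object is pulled back from a model of finite type, in which $\g_\O$ is replaced by $\g_\O/t^b$ with $b\gg0$. Write $\sigma$ and $\mathrm{pr}$ for the zero section and the projection of $X\times\g_\O$. Thus $\Xi=\sigma^*i_*$. By the support of an object we mean its support in $\Gr$.

The classical part $\cR^{\rm cl}_\lambda$ of $\cR$ over $\Gr_\lambda$ is the kernel of the surjection $\Gr_\lambda\times\g_\O\to T\Gr_\lambda$. For a $G_\O\rtimes\Gm^{\rm rot}$-equivariant vector bundle $E$ on $\Gr_\lambda$, put $\O_\lambda(E)=\O_{\cR^{\rm cl}_\lambda}\otimes E\lr{-\frac12d_\lambda}$. We write $\O_\lambda$ when $E$ is trivial of rank one. The Koszul resolution gives
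\begin{equation}\label{eq:open}
\Xi\,\O_\lambda(E)=\bigoplus_iE\otimes\Omega^i_{\Gr_\lambda}[i]\lr{i-\tfrac12d_\lambda}.
\end{equation}

Over a field, the stabilizer of $t^\lambda$ in $G_\O\rtimes\Gm^{\rm rot}$ is a limit of smooth connected groups in which $\tT$ is its own centralizer. Under a surjection of such groups, the centralizer of a torus maps onto the centralizer of its image. Hence
\begin{equation}\label{eq:trivial}
\text{$E$ is equivariantly trivial if $\tT$ acts trivially on its fiber at $t^\lambda$.}
\end{equation}

\subsection{Koszul perverse t-structure}
By \cite[Secs.~3--4]{AB10}, the following conditions, imposed for all $\lambda$ and $n$, define a bounded t-structure on $\Coh^{\hGO}(X)$.
\begin{itemize}
\item $M\le0$ if the cohomology sheaves of $M_n$ vanish along $\Gr_\lambda$ in degrees $>-\frac12d_\lambda-n$.
\item $M\ge0$ if the local cohomology sheaves of $M_n$ along $\Gr_\lambda$ vanish in degrees $<-\frac12d_\lambda-n$.
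\end{itemize}
Indeed, this perversity is monotone and comonotone. Over a field it is strictly so, and the heart has finite length. The shift $(1)$ is t-exact.

\begin{lemma}\label{lem:tstr}
\begin{enumerate}
\item Every $\cN\in\Coh^{\hGO}(X\times\g_\O)$ is a finite iterated extension of the objects $\mathrm{pr}^*(\sigma^*\cN)_n$.
\item The functor $\Xi$ is conservative, and it is t-exact for a unique t-structure on $\Coh^{\hGO}(\cR_{X,a})$.
\end{enumerate}
The same holds over stable open subsets of $X$ and for the models of finite type.
\end{lemma}

\begin{proof}
Let $n$ be the lowest dilation degree of $\cN\ne0$. Then $\cN_n=(\sigma^*\cN)_n$, and $\sigma^*$ sends the cone of $\mathrm{pr}^*\cN_n\to\cN$ to $(\sigma^*\cN)_{>n}$. This proves (1) and conservativity.

Let $M,M'$ lie in the heart on $X$, with pure dilation degrees $n,n'$. We have
\[
\Hom(\mathrm{pr}^*M,\mathrm{pr}^*M'[j])=\Hom(M,M'\otimes\Sym^{n-n'}\g_\O^*[j]).
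\]
This vanishes for $n<n'$ and equals $\Hom(M,M'[j])$ for $n=n'$. So (1) gives a semiorthogonal decomposition. For $n>n'$ the group vanishes when $j\le0$, because $M'\otimes\Sym^{n-n'}\g_\O^*[n-n']$ is a filtered colimit of objects of the heart. Under this vanishing condition, the t-structures on the components glue to one for which the projection functors are t-exact \cite[Lem.~2.1]{CP10}. Thus $\sigma^*$ is t-exact.

Coherent complexes on $\cR_{X,a}$ are modules in $\Coh^{\hGO}(X\times\g_\O)$ over the Koszul algebra $\mathcal A$. Since $\sigma^*\mathcal A=\bigoplus_j\bigwedge^jQ^*[j]$ and $Q^*$ has dilation degree $1$, the functor $\mathcal A\otimes-$ is t-exact. Hence the truncations of a module are modules. The bar resolution shows that there are no module maps from degrees $\le0$ to degrees $>0$. This gives the t-structure. It is unique by conservativity.
\end{proof}

We obtain a bounded t-structure on $\sD$, with heart $\KP$ and cohomology functors $\HK^j$. Restriction to a stable open $U\subset X$ is t-exact. It is the Verdier quotient by the objects supported on the complement, since coherent sheaves extend from open substacks. On hearts it is therefore a Serre quotient functor.

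\begin{lemma}\label{lem:simples}
Over a field, $\KP$ has finite length. Every simple object has support $\bGr_\lambda$ for some $\lambda$. It is determined by its restriction away from the boundary of $\Gr_\lambda$. The restrictions which occur are the $\O_\lambda(E)(n)$, with $E$ irreducible and $n\in\Z$.
\end{lemma}

\begin{proof}
Finite length follows from the exactness and faithfulness of $\Xi$. For the rest, we may work on an open set in which $\Gr_\lambda$ is closed, with objects supported on $\Gr_\lambda$. The $\O_\lambda(E)(n)$ lie in the heart by \eqref{eq:open}. They generate the triangulated category, by d\'evissage to the vector bundle $\cR_\lambda^{\rm cl}$ and the argument for Lemma~\ref{lem:tstr}(1). So it suffices to show that they are simple.

To an object $\cF$ of the heart attach $\sum_m\ell_mz^m$, where $\ell_m$ is the generic length of the shifted sheaf $(\Xi\cF)_m$. This invariant is additive, so by \eqref{eq:open} it is always divisible by $(1+z)^{d_\lambda}$. On a subobject of $\O_\lambda(E)(n)$ it must then equal $rz^{n-d_\lambda/2}(1+z)^{d_\lambda}$. The lowest coefficient $r$ is the rank of an equivariant subbundle of $E$. Hence the subobject is zero or everything.
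\end{proof}

We define $\cL_\lambda$ to be the simple object which extends $\O_\lambda$.

\subsection{Convolution}
Put $Y=[\hGO\backslash\g_\O]$ and $\mathfrak R=[\hGO\backslash\cR]$. Then $\mathfrak R$ is the fiber product of two copies of $Y$ over $[\widehat G_\K\backslash\g_\K]$. The convolution $\cF*\cG$ is the pushforward of $\cF\boxtimes_Y\cG$ along $\mathfrak R\times_Y\mathfrak R\to\mathfrak R$. It is coherent, because this map is ind-proper and coherent complexes have finite Tor-amplitude over $Y$, as one sees on models of finite type. Base change gives the associativity constraint. The unit is $\one=\O_{\{t^0\}\times\g_\O}$. Convolution on $\Coh^{\hGO}(\Gr)$ is defined in the same way. The next lemma is implicit in \cite[Sec.~5.3]{CW23} and \cite[Sec.~5.1]{Li26}.

\begin{lemma}\label{lem:conv}
$\Xi(\cF*\cG)$ is a finite iterated extension of the objects $\Xi\cF*(\Xi\cG)_n$.
\end{lemma}

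\begin{proof}
Put $\mathfrak H=[\hGO\backslash\Gr]$ and $\mathfrak B=[\hGO\backslash\mathrm{pt}]$. The convolution map followed by $i$ factors as
\[
\mathfrak R\times_Y\mathfrak R\xrightarrow{1\times i}\mathfrak R\times_{\mathfrak B}\mathfrak H\xrightarrow{i\times1}Y\times_{\mathfrak B}\mathfrak H\times_{\mathfrak B}\mathfrak H\to Y\times_{\mathfrak B}\mathfrak H.
\]
Pushforward along the first map gives $\cF\boxtimes_Yi_*\cG$. By Lemma~\ref{lem:tstr}(1), this is an iterated extension of the $\cF\boxtimes_{\mathfrak B}(\Xi\cG)_n$. Now push forward along the other two maps and apply $\sigma^*$.
\end{proof}

\subsection{The factorization structure}\label{subsec:fact}
We recall the construction of \cite[Sec.~7]{CW23}; see also \cite[Sec.~3.4]{Li26}. Replace the formal disc by the formal neighborhood of $n$ points $x_1,\dots,x_n\in\mathbb A^1$. This gives global versions of $Y$, $\Gr$, $\mathfrak R$, $\Xi$ and convolution. They are invariant under translation, so we view them over $\Sigma=\mathbb A^n/\mathbb G_{\rm a}\cong\mathbb A^{n-1}$. Loop rotation scales $\Sigma$.

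Restriction to the disc with coordinate $t-x_j$ gives a map $Y_\Sigma\to Y$. Beauville--Laszlo gluing identifies $Y_\Sigma\times_Y\mathfrak R$ with the stack of modifications at $x_j$, which maps to $\mathfrak R_\Sigma$. Let $\eta_j$ be the resulting pull-push functor, and put
\[
\cC(\cF_1,\dots,\cF_n)=\eta_1\cF_1*\dots*\eta_n\cF_n.
\]
This object has the following properties.
\begin{itemize}
\item[(F1)] Its restriction to $x_j=x_{j+1}$ is $\cC(\dots,\cF_j*\cF_{j+1},\dots)$, compatibly with associativity.
\item[(F2)] Where the points split into two disjoint groups, it is the external product of the objects for the two groups. This holds for any order of the factors, compatibly with (F1) and with further splitting.
\end{itemize}
Both follow from identifications of fiber products, by base change and the projection formula. They do not depend on the base ring.

For $n=2$, write $\Sigma=\operatorname{Spec}\Bbbk[x]$. Suppose $\cF,\cG$ live over $X$. The global twisted product $X\ttimes X$ is locally isomorphic to $X\times X\times\Sigma$. So $\eta_1\cF*\eta_2\cG$ and $\eta_2\cG*\eta_1\cF$ both live over the schematic closure of $X\times X\times\{x\ne0\}$ in $\Gr_\Sigma$. We always work over this closure. On it $x$ is a nonzerodivisor, so its fiber at $x=0$ is a classical subscheme of $\Gr$.

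\section{The full subcategory $\tKP$}\label{sec:weights}

\subsection{Weight functors}
Let $S_\mu\subset\Gr$ be the semi-infinite orbit of points attracted to $t^\mu$ by $\gamma$. We use the following facts from \cite[Secs.~3, 7]{MV07} and \cite[Sec.~5.3]{Zhu17}.
\begin{itemize}
\item $S_\mu\cap X$ is closed in the affine open set $X\cap t^\mu L^{<0}G$.
\item $S_{\le\mu}=\bigcup_{\nu\le\mu}S_\nu$ is closed.
\item On each geometric fiber, $S_\mu\cap\Gr_\lambda$ has $m_\lambda(\mu)$ irreducible components, all of codimension $\lr{\rho,\lambda-\mu}$ in $\Gr_\lambda$.
\end{itemize}
For $M\in\Coh^{\hGO}(\Gr)$, take cohomology with supports and set
\[
\Phi_\mu(M)=\bigoplus_n\RG_{S_\mu}(M_n)[-n-\lr{\rho,\mu}].
\]
This is a complex of $\tT\times\Gm^{\rm dil}$-modules, usually of infinite rank. For $\cF\in\sD$ put $\Phi_\mu(\cF)=\Phi_\mu(\Xi\cF)$.

\begin{proposition}\label{prop:exact}
The functors $\Phi_\mu$ are t-exact and jointly conservative.
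\end{proposition}

\begin{proof}
Fix $n$ and a connected component of $\Gr$.

Let $M\ge0$. Then $\RG_{S_\mu}(M_n)$ is an iterated extension of the complexes
\[
\RG_{S_\mu\cap\Gr_\lambda}(\mathcal H^i_{\Gr_\lambda}M_n)[-i],\qquad i\ge-\lr{\rho,\lambda}-n.
\]
The sheaves $\mathcal H^i_{\Gr_\lambda}M_n$ are built by extensions and filtered unions from equivariant coherent sheaves on $\Gr_\lambda$. These in turn are built from vector bundles on $\Gr_\lambda$ and on its closed fibers. By smoothness, their local cohomology along $S_\mu\cap\Gr_\lambda$ vanishes below degree $\lr{\rho,\lambda-\mu}$. Hence $\Phi_\mu(M)\ge0$.

Let $M\le0$, and put $\cE=\mathcal H^i(M_n)$ and $r=-i-n$. Let $X_j$ be the union of the $S_\nu\cap X$ with $\lr{\rho,\nu}\le r-j$. These sets are closed, and $\cE$ is supported on $X_0$. Each difference $X_j\setminus X_{j+1}$ is a disjoint union of affine schemes $S_\nu\cap X$. Let $u$ be the inclusion of $X\setminus X_{j+1}$. Quasi-coherent sheaves supported on $X_j\setminus X_{j+1}$ are acyclic for $u_*$ and for global sections. The triangle
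\[
R\underline\Gamma_{X_{j+1}}\cE\to R\underline\Gamma_{X_j}\cE\to u_*u^*R\underline\Gamma_{X_j}\cE
\]
shows by induction that $R\underline\Gamma_{X_j}\cE$ lies in degrees $\le j$. Therefore $\RG_{S_\mu}(\cE)$ lies in degrees $\le r-\lr{\rho,\mu}$. Hence $\Phi_\mu(M)\le0$.

Finally, let $\Gr_\lambda$ be a maximal orbit in the support of $M$. Then $S_\lambda\cap\Gr_\lambda$ is affine, is open in the union of the orbits meeting the support, and meets every fiber of $\Gr_\lambda$ over $\Bbbk$. So $\Phi_\lambda(M)\ne0$.
\end{proof}

\begin{proposition}\label{prop:Kunneth}
$\Phi_\mu(\cF*\cG)$ is a finite iterated extension of the complexes
\[
\Phi_\nu(\cF)\otimes\Phi_{\mu-\nu}(\cG)_n,
\]
where $\tT$ acts on the second factor through the automorphism $\tau\mapsto t^{-\nu}\tau t^\nu$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:conv}, and stratify the preimage of $S_\mu$ in $\Gr\ttimes\Gr$ by the orbit $S_\nu$ of the first coordinate. The section $t^\nu L^{<0}G\subset G_\K$ trivializes the twisted product over an open neighborhood of $S_\nu$. It identifies the stratum with $S_\nu\times S_{\mu-\nu}$, with the stated action of $\tT$. The K\"unneth formula finishes the proof.
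\end{proof}

\begin{definition}
Call a character of $\tT$ \emph{admissible} if it is trivial or pairs negatively with $\gamma$. Let $\sD_0\subset\sD$ consist of the $\cF$ for which all characters occurring in the cohomology of all $\Phi_\mu(\cF)$ are admissible. For $\cF\in\sD_0$ put
\[
\bF_\mu(\cF)=\Phi_\mu(\cF)^T=\Phi_\mu(\cF)^{\tT}.
\]
Let $\cS\subset\sD_0\cap\KP$ consist of the $\cF$ for which each $\bF_\mu(\cF)$ lies in dilation degree $-\lr{\rho,\mu}$.
\end{definition}

By Proposition~\ref{prop:exact}, $\sD_0$ is stable under truncation, and both $\sD_0\cap\KP$ and $\cS$ are Serre subcategories of $\KP$. The automorphism in Proposition~\ref{prop:Kunneth} is the identity on $T$. So $\sD_0$ is stable under convolution.

\subsection{Bott--Samelson objects}
Let $I\subset G_\O$ be the Iwahori subgroup determined by $B$. For $\lambda\in\Pv_+$, let $w$ be the shortest element of $Wt^\lambda W$. Choose a reduced expression $w=s_1\cdots s_l\omega$, with $\omega$ of length zero. Let $a_j$ and $\mathbf P_j$ be the simple affine root and the parahoric subgroup of $s_j$. Put
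\[
Z_\lambda=G_\O\times^I\mathbf P_1\times^I\dots\times^I\mathbf P_l/I,\qquad
f[g,p_1,\dots,p_l]=gp_1\cdots p_l\omega\,t^0\in\bGr_\lambda.
\]
Then $Z_\lambda$ is smooth and projective, and the divisors $D_j=\{p_j\in I\}$ form a normal crossings divisor $D$. By minimality of $w$, the set $f(D)$ misses $\Gr_\lambda$. The complement of $D$ is a single $G_\O$-orbit. It maps smoothly onto $\Gr_\lambda$, with geometrically connected fibers.

The infinitesimal action on $\Gr$ factors as
\[
\g_\O\otimes\O_{Z_\lambda}\to T_{Z_\lambda}(-\log D)\to T_{Z_\lambda}\xrightarrow{df}f^*Q.
\]
So the derived zero loci in $Z_\lambda\times\g_\O$ of the maps to $T_{Z_\lambda}$ and to $T_{Z_\lambda}(-\log D)$ both map properly to some $\cR_{X,a}$. Push forward their structure sheaves and apply $\lr{-\frac12d_\lambda}$. We obtain a morphism $\cB_\lambda\to\cJ_\lambda$ in $\sD$, which is an isomorphism over $\Gr_\lambda$, with
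\begin{equation}\label{eq:BJ}
\Xi\cB_\lambda=\bigoplus_if_*\Omega^i[i]\lr{i-\tfrac12d_\lambda},\qquad
\Xi\cJ_\lambda=\bigoplus_if_*\Omega^i(\log D)[i]\lr{i-\tfrac12d_\lambda}.
\end{equation}

The $T$-fixed points of $Z_\lambda$ are the $z=[u,\sigma_1,\dots,\sigma_l]$, with $u\in W$ and $\sigma_j\in\{1,s_j\}$. Their tangent weights are real affine roots. The point $z$ lies in $D_j$ exactly when $\sigma_j=1$, and the normal weight is then $u\sigma_1\cdots\sigma_{j-1}(-a_j)$. Root subgroups give an equivariant chart at $z$ isomorphic to the tangent space, in which $D$ is a union of coordinate hyperplanes. Similar charts exist on $\Gr_\lambda$ and on $Z_\kappa\ttimes Z_\lambda$.

\begin{lemma}\label{lem:cell}
Consider such a chart at $z$. Let $\delta$ be a cocharacter of $\tT$ which pairs nontrivially with every tangent weight. Let $C_z$ be the attracting cell of $z$, and let $c$ be its codimension. For an equivariant vector bundle $\cE$, the complex $\RG_{C_z}(\cE)$ is a free module in degree $c$. Its character is that of
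\[
\cE_z\otimes\det T_z^-\otimes\Sym\big(T_z^-\oplus(T_z^+)^*\big),
\]
where $T_z^\pm$ are the $\delta$-positive and $\delta$-negative parts of the tangent space. In particular:
\begin{enumerate}
\item For $\cE=\Omega^i$, all characters are $\delta$-negative, except for one trivial character when $i=c$.
\item Let $\cE=\Omega^i(\log D)$. If some normal weight to $D$ at $z$ is $\delta$-negative, then all characters are $\delta$-negative. Otherwise $C_z\not\subset D$, and all characters are $\delta$-negative except for $\binom r{i-c}$ trivial ones. Here $r$ is the number of components of $D$ through $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cell is the linear subspace $T_z^+$, so the formula is a \v Cech computation. All nonconstant monomials in the symmetric algebra are $\delta$-negative. A monomial form cancels the $\delta$-weight of $\det T_z^-$ exactly when it contains $dy$ for every coordinate $y$ on $T_z^-$, and its other factors are of the form $dy/y$. Every other monomial form leaves a negative weight. If $y=0$ is a component of $D$, the generator $dy$ is replaced by $dy/y$, which has weight zero. Both assertions follow.
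\end{proof}

For $\delta=\gamma$, the set $f^{-1}(S_\mu)$ is the union of the cells $C_z$ with $f(z)=t^\mu$. By projectivity, cells can be ordered so that initial unions are closed. Thus cohomology with supports in $f^{-1}(S_\mu)$ is an iterated extension of the $\RG_{C_z}$. It follows that $\cB_\lambda,\cJ_\lambda\in\sD_0$. Moreover, by Lemma~\ref{lem:cell}(1), the module $\bF_\mu(\HK^j\cB_\lambda)$ lies in dilation degree $j-\lr{\rho,\mu}$, and
\begin{equation}\label{eq:count}
\operatorname{rank}\bF_\mu(\HK^j\cB_\lambda)=\#\{z: f(z)=t^\mu,\ \operatorname{codim}C_z=j+\lr{\rho,\lambda-\mu}\}.
\end{equation}
In particular $\HK^j(\cB_\lambda)(-j)\in\cS$.

\subsection{Description of $\tKP$ by weights}

\begin{theorem}\label{thm:simples}
Over a field, the simple objects of $\sD_0\cap\KP$ are the $\cL_\lambda(n)$, and those of $\cS$ are the $\cL_\lambda$. We have $\dim\bF_{w\lambda}(\cL_\lambda)=1$ for $w\in W$, and $\bF_\mu(\cL_\lambda)=0$ unless $m_\lambda(\mu)\ne0$. Over any $\Bbbk$, we have $\cS=\tKP$, and the $\bF_\mu$ are jointly conservative on $\sD_0$.
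\end{theorem}

\begin{proof}
First let $\Bbbk$ be a field. Let $\cL\in\sD_0$ be the simple object extending $\O_\lambda(E)(n)$. The set $S_{w\lambda}\cap\bGr_\lambda$ is an attracting cell of $\Gr_\lambda$. By \eqref{eq:open} and Lemma~\ref{lem:cell}, every character of the fiber of $E$ at $t^{w\lambda}$ occurs in $\Phi_{w\lambda}(\cL)$. So every character $\chi$ of the fiber at $t^\lambda$ satisfies $\lr{w\chi,\gamma}\le0$ for all $w\in W$. These numbers sum to zero. Thus $\lr{\chi,\gamma}=0$, and the admissible character $\chi$ is trivial. By \eqref{eq:trivial}, $\cL=\cL_\lambda(n)$. The same computation shows that $\bF_{w\lambda}(\cL)$ is a line in dilation degree $n-\lr{\rho,w\lambda}$. Hence $\cL\in\cS$ forces $n=0$.

Conversely, \eqref{eq:count} gives $\bF_\lambda(\HK^0\cB_\lambda)\ne0$. So $\HK^0\cB_\lambda$ has a composition factor with support $\bGr_\lambda$. This factor lies in $\cS$, and hence it is $\cL_\lambda$. The vanishing of $\bF_\mu(\cL_\lambda)$ holds because $S_\mu$ misses $\bGr_\lambda$ when $m_\lambda(\mu)=0$. This proves all assertions over a field.

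Over $\Z$, the $\Phi_\mu$ commute with base change. A complex of abelian groups vanishes if its tensor product with each prime field does. So the last two assertions follow from the case of fields.
\end{proof}

\begin{corollary}\label{cor:fiber}
Let $\cF\in\cS$, and let $U$ be a locally closed union of semi-infinite orbits. Then $\RG_U(\Xi\cF)^T$ lies in degree zero and is canonically $\bigoplus_{S_\mu\subset U}\bF_\mu(\cF)$. Moreover,
\[
\RG(\Gr,\Xi\cF)=\bF(\cF)=\bigoplus_\mu\bF_\mu(\cF).
\]
Thus $\bF$ is exact and faithful on $\cS$, and loop rotation acts trivially on it.
\end{corollary}

\begin{proof}
Filter $U$ by the value of $\lr{\rho,\mu}$. Each layer is a topological disjoint union of orbits. The layer $\lr{\rho,\mu}=r$ contributes the sum of its $\bF_\mu(\cF)$, in degree zero and in dilation degree $-r$. So the dilation grading splits the filtration. For $U=\Gr$, the characters which occur are admissible, and they form a $W$-stable set because $G$ acts. As in the preceding proof, they are all trivial.
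\end{proof}

Call $\cF\in\cS$ \emph{flat} if $\bF(\cF)$ is free over $\Bbbk$. Let $\cF,\cG\in\cS$. By Proposition~\ref{prop:Kunneth}, $\bF_\mu(\cF*\cG)$ is an iterated extension of the $\bF_\nu(\cF)\otimes^L\bF_{\mu-\nu}(\cG)$. Hence all $\HK^j(\cF*\cG)$ lie in $\cS$, and they vanish for $j>0$. If $\cF$ and $\cG$ are flat, then $\cF*\cG$ is a flat object of $\cS$. This proves Theorem~\ref{thm:main}(1).

\section{Tannakian structure on $\tKP$}\label{sec:Tannaka}

\subsection{The fiber functor and the commutativity constraint}

\begin{proposition}\label{prop:tensor}
For flat $\cF,\cG\in\cS$ there are natural isomorphisms
\[
J:\bF(\cF)\otimes\bF(\cG)\to\bF(\cF*\cG),\qquad \mathbf r:\cF*\cG\to\cG*\cF.
\]
The isomorphism $J$ is associative and preserves the $\Pv$-gradings. It identifies $\bF(\mathbf r)$ with the flip.
\end{proposition}

\begin{proof}
\textbf{Step 1} (Construction of $J$). For flat $\cF_j$, put $\cE=\RG(\Gr_\Sigma,\Xi\,\cC(\cF_1,\dots,\cF_n))$. This is a coherent complex of $\Bbbk[\Sigma]$-modules, graded by loop weight. By (F1), its fiber at the origin is the free module $\bF(\cF_1*\dots*\cF_n)$, in degree zero and loop weight zero. The graded Nakayama lemma gives a canonical isomorphism
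\begin{equation}\label{eq:const}
\cE\cong\bF(\cF_1*\dots*\cF_n)\otimes\Bbbk[\Sigma].
\end{equation}
On the locus of distinct points, (F2) gives an equivariant isomorphism $\phi:\bigotimes_j\bF(\cF_j)\otimes\O\to\cE$. For $n=2$ this locus is $\Gm$, so $\phi$ is constant with respect to \eqref{eq:const}. We define $J$ to be its value.

\textbf{Step 2} (Associativity). For $n=3$, $\phi$ is a matrix of loop-invariant functions on the complement of three lines in $\mathbb A^2$. Near any of these lines, away from the origin, (F2) identifies $\cE$ with a tensor product of the families for two points and one point. Under this identification $\phi=J\otimes1$. So $\phi$ is regular away from the origin, hence everywhere, and hence it is constant. Its values on the lines $x_1=x_2$ and $x_2=x_3$ are $J(J\otimes1)$ and $J(1\otimes J)$. These are therefore equal.

\textbf{Step 3} (Gradings). Let $n=2$ and $\cC=\cC(\cF,\cG)$. Take $v_1\in\bF_{\mu_1}(\cF)$ and $v_2\in\bF_{\mu_2}(\cG)$, and put $\mu=\mu_1+\mu_2$. Let $U\subset\Gr_\Sigma$ be the complement of the global version of $S_{\le\mu}$ (see \cite[Sec.~6]{MV07}). That closed set has special fiber $S_{\le\mu}$, and its other fibers contain $S_{\le\mu_1}\times S_{\le\mu_2}$.

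Put $N=\RG(U,\Xi\cC)^T$. The constant section $J(v_1\otimes v_2)$ restricts to an element of $H^0(N)$ which vanishes for $x\ne0$. By Corollary~\ref{cor:fiber}, the derived fiber of $N$ at $x=0$ has no $H^{-1}$. So $H^0(N)$ has no $x$-torsion, and the element is zero. Thus $J(v_1\otimes v_2)\in\bigoplus_{\nu\le\mu}\bF_\nu(\cF*\cG)$. Its dilation degree is $-\lr{\rho,\mu}$, so it lies in $\bF_\mu(\cF*\cG)$.

\textbf{Step 4} (Commutativity). Let $\cC'=\eta_2\cG*\eta_1\cF$. By (F2), $\cC$ and $\cC'$ are isomorphic for $x\ne0$. This isomorphism is an element of $\colim_{m\ge0}\Hom(\cC,x^{-m}\cC')$. The cone of $x^{1-m}\cC'\to x^{-m}\cC'$ is $(\cG*\cF)\{m'\}$ on the special fiber, where $|m'|=m$. For $m>0$ we claim that
\[
\Hom(\cF*\cG,(\cG*\cF)\{m'\}[j])=0\qquad(j\le0).
\]
For $j<0$ this holds because both objects lie in the heart. For $j=0$, the image of a morphism lies in $\cS$, and its $\bF_\mu$ have loop weights both $0$ and $-m'$. So the image is zero. These arguments apply on the special fiber itself, since pushforward to $\sD$ is t-exact and conservative.

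All transition maps in the colimit are therefore bijective, and the isomorphism extends to a morphism $\cC\to\cC'$. Let $\mathbf r$ be its special fiber. By \eqref{eq:const}, $\bF(\mathbf r)$ corresponds to the flip. Since $\bF$ is exact and faithful, $\mathbf r$ is a natural isomorphism.
\end{proof}

For the rest of this section and the next, let $\Bbbk=k$ be a field. An object with one-dimensional $\bF$ is an $\cL_\lambda$ with $\lambda$ central. It is invertible, since $\cL_\lambda*\cL_{-\lambda}$ is one-dimensional of weight zero. In this situation rigidity is automatic \cite[Prop.~1.20]{DM82}. Tannakian duality \cite[Thm.~2.11]{DM82} gives
\[
\cS\cong\Rep(H)
\]
for an affine group scheme $H$ over $k$. The grading gives a homomorphism $\Tv\to H$. Comparing weights, the dual of $\cL_\lambda$ is $\cL_{\lambda^\dagger}$. This is also its dual in $\sD$.

\subsection{Chern classes}
The following lemma is needed only when $G$ has a direct factor $Sp_{2n}$.

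\begin{lemma}\label{lem:Chern}
Suppose the simple root $\alpha$ lies in $2P$. There is a point $c(u)\in H(k[u])$, with $c(0)=1$, whose derivative $c'(0)$ has a nonzero component of weight $-\check\alpha$ in some representation.
\end{lemma}

\begin{proof}
All pairings of $\alpha$ with coroots are even, so $\alpha/2$ is minuscule. Let $V$ be the $G$-module with weights $W\alpha/2$. Only its weights $\pm\alpha/2$ pair nontrivially with $\check\alpha$.

Given $X$ and $a$, choose $b\gg0$. The subspaces $gV_\O/t^bV_\O$ define a map $\psi$ from $X$ to the Grassmannian of $t^{-b}V_\O/t^bV_\O$. The action of $t^{-a}\g_\O$ on $V_\K$ gives a map from $Q$ to the pullback of the tangent bundle. Now $\Xi\cF$ is a module over $\bigoplus_j\bigwedge^jQ^*[j]$. So the Chern classes $c_j\in H^j(\Omega^j)$ of the tautological bundle act on $\RG(U,\Xi\cF)$ for every open $U$. These operators are natural in $\cF$ and $U$, are $\tT$-invariant, and are independent of $X,a,b$. The operator $c_j$ raises dilation degrees by $j$.

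Put $c(u)=\sum_jc_ju^j$. The same construction works over $\operatorname{Spec}\Bbbk[x]$, with $t$ replaced by $t(t-x)$. It gives a loop-invariant, hence constant, operator on \eqref{eq:const}. For $x\ne0$ the tautological bundle is a direct sum, and the Whitney formula shows that the operator is $c(u)\otimes c(u)$. Hence $c(u)\in H(k[u])$, with $c'(0)=c_1$.

Choose $\lambda\in\Pv_+$ with $m=\lr{\alpha,\lambda}>0$. The set $U=(S_\lambda\cup S_{\lambda-\check\alpha})\cap\bGr_\lambda$ is open in $\bGr_\lambda$. The curve $s\mapsto x_\alpha(st^{m-1})t^\lambda$ lies in $S_\lambda$ and has limit $t^{\lambda-\check\alpha}$. Its composite with $\psi$ parametrizes a line, since only one basis vector of the lattice moves. Acting on a point of $Z_\lambda$ over $t^\lambda$ lifts this curve to a map $\mathbb P^1\to f^{-1}(U)$. The tautological bundle has degree $-1$ on it. Hence
\[
c_1\cdot1\ne0\quad\text{in }H^1(f^{-1}(U),\Omega^1)\subset H^0(U,\Xi\cB_\lambda).
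\]
By \eqref{eq:count}, the functor $\RG(U,\Xi-)^T$ kills $\HK^j\cB_\lambda$ for $j<0$. For $j>0$ it takes values in dilation degrees $>-\frac12d_\lambda$. We obtain a map
\[
(\bF_\lambda\oplus\bF_{\lambda-\check\alpha})(\HK^0\cB_\lambda)\to H^0(U,\Xi\cB_\lambda)
\]
which commutes with $c_1$ and has $1$ in its image. So the component $\bF_\lambda\to\bF_{\lambda-\check\alpha}$ of $c_1$ is nonzero on $\HK^0\cB_\lambda$.
\end{proof}

\section{A bound on the Tannakian group}\label{sec:bound}

\subsection{A vanishing theorem}

\begin{lemma}\label{lem:unit}
Let $\cN\in\sD$. If $\RG_{\{t^0\}}(\Xi\cN)$ has only negative loop weights, then $\RHom(\one,\cN)=0$. Also, $\RHom(\one,\one\lr n)$ is $k$ for $n=0$ and zero for $n>0$.
\end{lemma}

\begin{proof}
It suffices to prove this on each sufficiently large $\cR_{X,a}$. Let $E$ be the non-equivariant Hom complex from $\one$ to $\cN$. By descent, $\RHom(\one,\cN)$ is the totalization of
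\begin{equation}\label{eq:descent}
\big(\O(G_\O)^{\otimes\bullet}\otimes E\big)^{\Gm^{\rm rot}\times\Gm^{\rm dil}}.
\end{equation}
The rings $\O(G_\O)$ and $R=\O(\g_\O)$ have loop weights $\le0$. So for the first assertion it is enough to show that $E$ has negative loop weights.

We compute $E$ over the affine neighborhood $U=X\cap L^{<0}G$ of $t^0$. There $\cR_{X,a}$ has the Koszul algebra
\[
A=R\otimes\O(U)\otimes\textstyle\bigwedge(t^{-a}\g_\O/\g_\O)^*,
\]
and $\one$ corresponds to the augmentation $A\to R$. The augmentation ideal is a bounded complex of free $R$-modules on generators of positive loop weight. So the normalized bar resolution of $R$ is built from one copy of $A$ and from free $A$-modules on generators of positive weight.

We have $E=\RHom_A(R,N)$, where $N$ is the cohomology of $\cN$ with supports over $t^0$. By Lemma~\ref{lem:tstr}(1), $N$ is an iterated extension of the complexes $R\otimes\RG_{\{t^0\}}(\Xi\cN)_n$. So $N$ has negative weights. The bar resolution shows that $E$ does too.

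For $\cN=\one$, the same resolution shows that the fiber of $\RHom_A(R,R)\to R$ has negative weights. Then \eqref{eq:descent} gives
\[
\RHom(\one,\one\lr n)=\RG(G\times\Gm^{\rm dil},\O(\g)\lr n).
\]
This is zero for $n>0$. For $n=0$ it is $\RG(G,k)$, which equals $k$ \cite[II.4.13]{Ja03}.
\end{proof}

\begin{proposition}\label{prop:vanish}
If $\lambda\not\le\nu$, then $\RHom(\cL_\nu,\cJ_\lambda\lr n)=0$ for all $n$.
\end{proposition}

\begin{proof}
This complex is $\RHom(\one,\cL_{\nu^\dagger}*\cJ_\lambda\lr n)$. For $\cF\in\sD$, let $\Psi(\cF)$ be the part of loop weight $\ge0$ in $\RG_{\{t^0\}}(\Xi\cF*\Xi\cJ_\lambda)$. By Lemmas~\ref{lem:conv} and~\ref{lem:unit}, it suffices to show that $\Psi(\cL_\kappa)=0$ whenever $\lambda^\dagger\not\le\kappa$.

\textbf{Step 1} ($\Psi(\cB_\kappa)=0$). Let $h:Z_\kappa\ttimes Z_\lambda\to\Gr$ be the multiplication map. By \eqref{eq:BJ}, $\Xi\cB_\kappa*\Xi\cJ_\lambda$ is the direct image of a sum of shifted vector bundles. At the fixed points, this sum has the same characters as the forms with logarithmic poles along $Z_\kappa\ttimes D$.

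Take $\delta=(\gamma,b)$ with $b\gg0$. The only point of $\Gr$ attracted to $t^0$ is then $t^0$ itself. So $h^{-1}(t^0)$ is a union of attracting cells. We show that at each of their fixed points, some normal weight to the divisor has negative loop weight.

Let $(z',z)$ be such a point. Then $z'$ lies over some $t^\mu\in\bGr_\kappa$, and $z=[u,\sigma_1,\dots,\sigma_l]$ lies over $t^{-\mu}$. Since $\lambda^\dagger\not\le\kappa$, we have $t^{-\mu}\notin\Gr_\lambda$. So $z\in D$. Let $j$ be maximal with $\sigma_j=1$, and put
\[
v=u\sigma_1\cdots\sigma_{j-1},\qquad w'=s_{j+1}\cdots s_l\omega,\qquad\beta=w'^{-1}(a_j).
\]
The element $u'=t^\mu vw'$ fixes $t^0$, so it lies in $W$. The normal weight to $Z_\kappa\ttimes D_j$ is $t^\mu v(-a_j)=-u'\beta$. The affine root $\beta$ is positive, because $s_jw'>w'$. The element $s_jw'$ is a terminal segment of $w$, so it is shortest in $s_jw'W$. It therefore sends positive finite roots to positive affine roots. Since $s_jw'\beta=-a_j$, the root $\beta$ is not finite. Hence $\beta$ has positive loop weight, and $-u'\beta$ has negative loop weight.

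By Lemma~\ref{lem:cell}(2), all characters of $\RG_{\{t^0\}}(\Xi\cB_\kappa*\Xi\cJ_\lambda)$ are $\delta$-negative. They form a $W$-stable set. Averaging over $W$ shows that their loop weights are negative.

\textbf{Step 2} (Induction on $\kappa$). By \eqref{eq:count} and Theorem~\ref{thm:simples}, the composition factors of the $\HK^j\cB_\kappa$ are: one copy of $\cL_\kappa$, some $\cL_\kappa(j)$ with $j>0$, and shifts of $\cL_{\kappa'}$ with $\kappa'<\kappa$. By induction $\Psi$ kills the last kind. Suppose $\Psi(\cL_\kappa)\ne0$, and let $n$ be its lowest dilation degree. Then $\Psi(\cB_\kappa)_n\cong\Psi(\cL_\kappa)_n\ne0$. This contradicts Step 1.
\end{proof}

\subsection{Objects with simple socle}

\begin{lemma}\label{lem:J}
We have $\cJ_\lambda\in\sD^{\ge0}$. The composition factors of its cohomology objects are of the form $\cL_\nu(n)$, with $\nu\le\lambda$ and $n\ge0$. The sum of $\dim\bF(\cL_\nu)$ over the factors with $n=0$ is at most $\dim V_\lambda$.
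\end{lemma}

\begin{proof}
Fix $\mu$ and put $e=\lr{\rho,\lambda-\mu}$. By Lemma~\ref{lem:cell}(2), only cells $C_z\subset f^{-1}(S_\mu)$ not contained in $D$ contribute to $\bF_\mu(\cJ_\lambda)$. The set $f^{-1}(S_\mu)\setminus D$ has $m_\lambda(\mu)$ geometric irreducible components, all of codimension $e$. So such a cell has codimension $c\ge e$, and at most $m_\lambda(\mu)$ of them have $c=e$.

The contribution of $\Omega^i(\log D)$ vanishes unless $i\ge c$. It lies in degree $c-e$ and dilation degree $(i-e)-\lr{\rho,\mu}$. It is one-dimensional when $i=c$. The lemma now follows from Theorem~\ref{thm:simples}.
\end{proof}

For a finite downward closed set $\pi\subset\Pv_+$, let $\cS_\pi\subset\cS$ consist of the objects supported on $\bigcup_{\nu\in\pi}\Gr_\nu$.

\begin{proposition}\label{prop:socle}
Let $\lambda$ be maximal in $\pi$, and let $\cG\in\cS_\pi$ have socle $\cL_\lambda$. Then $\cG$ embeds in $\HK^0\cJ_\lambda$. In particular, $\dim\bF(\cG)\le\dim V_\lambda$.
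\end{proposition}

\begin{proof}
Put $\pi'=\pi\setminus\{\lambda\}$.

\textbf{Step 1} ($\cG/\cL_\lambda\in\cS_{\pi'}$). Remove the orbits indexed by $\pi'$. We claim that on the remaining open set every extension $\cN$ of $\O_\lambda$ by itself splits. The object $\cN$ is an ordinary sheaf. Its part $E$ of lowest dilation degree is an equivariant self-extension of $\O_{\Gr_\lambda}$ on an open subset of some $X$. The ideal of $\Gr_\lambda$ acts on $E$ through an invariant normal vector at $t^\lambda$. The normal space is contained in
\[
\g_\K/(\g_\O+\mathrm{Ad}_{t^\lambda}\g_\O),
\]
which has negative loop weights. So the ideal acts by zero, and $E$ is a vector bundle on $\Gr_\lambda$. It is trivial by \eqref{eq:trivial}. The multiplication map $\O_{\cR_\lambda^{\rm cl}}\otimes E\to\cN$ is an isomorphism by the five lemma. This proves the claim.

The restriction of $\cG$ is therefore $\O_\lambda^{\oplus m}$ for some $m$. No nonzero subobject of $\cG$ or subquotient of $\cL_\lambda$ restricts to zero. So the Serre quotient functor is bijective on $\Hom(\cL_\lambda,\cG)$, and $m=1$.

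\textbf{Step 2} (The embedding). The image of $\HK^0\cB_\lambda\to\HK^0\cJ_\lambda$ is a nonzero object of $\cS_\pi$. By Proposition~\ref{prop:vanish} and Lemma~\ref{lem:J}, $\HK^0\cJ_\lambda$ has no nonzero subobject in $\cS_{\pi'}$. Hence it contains $\cL_\lambda$. By Step 1 and Proposition~\ref{prop:vanish}, $\RHom(\cG/\cL_\lambda,\cJ_\lambda)=0$. So the inclusion extends to a map $\cG\to\HK^0\cJ_\lambda$. This map is injective on the socle, hence injective. The bound follows from Lemma~\ref{lem:J}.
\end{proof}

\begin{corollary}\label{cor:bound}
Let $C_\pi\subset\O(H)$ be the span of the matrix coefficients of objects of $\cS_\pi$. Then $\dim C_\pi\le\sum_{\lambda\in\pi}(\dim V_\lambda)^2$.
\end{corollary}

\begin{proof}
Let $\lambda$ be maximal in $\pi$ and $\pi'=\pi\setminus\{\lambda\}$. Let $C_\pi^\lambda$ be the $\lambda$-weight space for right translation, viewed as a module under left translation. For $\cG\in\cS_\pi$ we have $\Hom_H(\bF(\cG)^*,C_\pi^\lambda)=\bF_\lambda(\cG)$. So $C_\pi^\lambda$ has socle $\cL_{\lambda^\dagger}$. Applying Proposition~\ref{prop:socle} for $\pi^\dagger$ to its finite-dimensional submodules gives $\dim C_\pi^\lambda\le\dim V_\lambda$.

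Now use right translation. Since $\cS_{\pi'}$ is a Serre subcategory, $C_\pi/C_{\pi'}$ has no nonzero submodule in $\cS_{\pi'}$. Its socle is thus a sum of at most $\dim V_\lambda$ copies of $\cL_\lambda$. The injective hull of $\cL_\lambda$ among $C_\pi$-comodules has dimension at most $\dim V_\lambda$, again by Proposition~\ref{prop:socle}. Hence $\dim C_\pi/C_{\pi'}\le(\dim V_\lambda)^2$, and we conclude by induction.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Identification of the group}
We prove Theorem~\ref{thm:main}(2) over a field. It suffices to show that $H$ is connected reductive, with maximal torus $\Tv$ and the dual root datum. The statement about $\cL_\lambda$ then follows from its weights. The simple $H$-modules are absolutely simple, since their extremal weights have multiplicity one. So we may replace $H$ by its base change to the algebraic closure of $k$.

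Choose a $W$-invariant Euclidean norm on $\Pv$. Let $C(r)$ be $C_\pi$ for $\pi=\{\lambda\in\Pv_+:|\lambda|\le r\}$. Then $C(r)C(r')\subset C(r+r')$. Corollary~\ref{cor:bound} and Weyl's dimension formula give
\begin{equation}\label{eq:growth}
\dim C(r)\le N(r):=\sum_{|\lambda|\le r}(\dim V_\lambda)^2\sim\mathrm{const}\cdot r^d,\qquad d=\dim G,
\end{equation}
with a positive constant.

Choose a quotient $\overline H$ of $H$ of finite type, into which $\Tv$ embeds, and through which the representations of Lemma~\ref{lem:Chern} factor. By \eqref{eq:growth}, $\dim\overline H\le d$. The functions on its component group lie in $C(0)=k$, so $\overline H$ is connected. Let $M$ be the maximal reductive quotient of $\overline H_{\rm red}$.

In characteristic zero put $q=1$. In characteristic $p$, choose a power $q$ of $p$ such that the $q$-th Frobenius of $\overline H$ has schematic image $(\overline H_{\rm red})^{(q)}$. In both cases we obtain a faithfully flat homomorphism
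\[
\varphi:H\to M^{(q)}.
\]
Twisting an $M$-module and pulling it back by $\varphi$ multiplies its $\Tv$-weights by $q$. Distinct simple $M$-modules give distinct simple $H$-modules.

\textbf{Step 1} ($\overline H_{\rm red}=M\cong\Gv$). The $\Tv$-characters of the simple $H$-modules are linearly independent, by Theorem~\ref{thm:simples}. So the representation ring of $M$ embeds in $\Z[\Pv]$. Comparing transcendence degrees, $\Tv$ is a maximal torus of $M$.

Let $\lambda\in\Pv$, and consider the simple $M$-module with extremal weight $\lambda$. The vertices of its weight polytope form the orbit $W_M\lambda$. By Theorem~\ref{thm:simples} they also form a $W$-orbit. So $W_M\lambda=W\lambda$ for all $\lambda$, and hence $W_M=W$. Comparing reflections, the roots of $M$ are $n_\alpha\check\alpha$ for positive rational numbers $n_\alpha$, and the coroots are $\alpha/n_\alpha$. In particular $\dim M=d$, so $M=\overline H_{\rm red}$.

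The weights of an indecomposable $H$-module are congruent modulo the coroot lattice of $G$, since the corresponding object lives on one component of $\Gr$. Hence $n_\alpha\check\alpha$ lies in that lattice, and $n_\alpha\in\Z$. Also $2/n_\alpha=\lr{\alpha/n_\alpha,\check\alpha}\in\Z$, so $n_\alpha\in\{1,2\}$.

Suppose $n_\alpha=2$. We may take $\alpha$ simple, and we have $\alpha\in2P$. The point $c(u)$ of Lemma~\ref{lem:Chern} maps into $\overline H_{\rm red}$, because $k[u]$ is reduced. So $-\check\alpha$ is a weight of $\operatorname{Lie}M$, a contradiction. Thus all $n_\alpha=1$, and $M\cong\Gv$.

\textbf{Step 2} ($H=M$). The matrix coefficients of $\Gv$-modules with weights of norm $\le r$ span a space of dimension $N(r)$ \cite[II.4.20 and Ch.~II.A]{Ja03}. Hence
\[
\dim\big(C(r)\cap\O(M^{(q)})\big)\ge N(r/q).
\]
Let $K=\ker\varphi$. The generic rank of $\O(H)$ over $\O(M^{(q)})$ is $\dim\O(K)$. Suppose that $s$ elements of $C(r_0)$ are linearly independent over $\O(M^{(q)})$. Then $sN(r/q)\le N(r+r_0)$ for all $r$. By \eqref{eq:growth}, $s\le q^d$. So $K$ is finite, of order at most $q^d$.

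On the other hand, $K$ surjects onto $\overline K=\ker(\overline H\to M^{(q)})$. The latter contains the $q$-th Frobenius kernel of $M$, which has order $q^d$. So these three group schemes coincide. It follows that $H=\overline H$. The subgroup $M$ contains $\ker\varphi$ and surjects onto $M^{(q)}$, so $H=M$. \qed

\subsection{Extension groups}\label{subsec:ext}
We prove Theorem~\ref{thm:main}(3) over a field. Let $\nabla_\lambda\in\cS$ correspond to the induced module of highest weight $\lambda$. It has socle $\cL_\lambda$ and dimension $\dim V_\lambda$. Proposition~\ref{prop:socle} and Lemma~\ref{lem:J} give a triangle
\begin{equation}\label{eq:triangle}
\nabla_\lambda\to\cJ_\lambda\to\cN_\lambda,
\end{equation}
where $\cN_\lambda\in\sD^{\ge0}$ has only composition factors $\cL_\nu(m)$ with $\nu\le\lambda$ and $m>0$.

We claim that $\RHom(\one,\cL_\lambda(n))=0$ for all $n>0$. For $\lambda=0$ this is Lemma~\ref{lem:unit}. For $\lambda\ne0$, assume the claim for all $\nu<\lambda$. Proposition~\ref{prop:vanish} gives $\RHom(\one,\cJ_\lambda(n))=0$, so
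\[
\Ext^i(\one,\cL_\lambda(n))\cong\Ext^i(\one,\nabla_\lambda(n))\cong\Ext^{i-1}(\one,\cN_\lambda(n)).
\]
The left side vanishes for $i<0$. If it vanishes in degrees $<i$ for all $n>0$, then the right side vanishes. The claim follows by induction on $i$.

The claim, Proposition~\ref{prop:vanish} and \eqref{eq:triangle} show that $\RHom(\one,\nabla_\lambda)=0$ for $\lambda\ne0$. Also $\RHom(\one,\one)=k$. The same formulas hold in $D^b\Rep(\Gv)$ \cite[II.4.13]{Ja03}, and the $\nabla_\lambda$ generate that category. So the comparison map
\[
\Ext^i_{\cS}(\cF,\cG)\to\Hom_{\sD}(\cF,\cG[i])
\]
is bijective for $\cF=\one$ and all $\cG$. Replacing $\cG$ by $\cF^\vee*\cG$ gives the general case. \qed

\begin{proof}[Proof of Corollary~\ref{cor:IC}]
Represent $\cL_\lambda$ by a simple object on a model of finite type. There $\Xi$ has right adjoint $i^!\sigma_*$. Its left adjoint is $i^*\sigma_*$, up to a line bundle and a shift $(n)$. The Koszul resolutions show that both adjoints become t-exact after composing with $\Xi$, so both are t-exact. They do not enlarge supports. Hence $\Xi\cL_\lambda$ has no nonzero subobject or quotient supported on the boundary of $\Gr_\lambda$. By \eqref{eq:open},
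\[
\Xi\cL_\lambda=\bigoplus_i\mathcal{IC}(\Omega^i)[i]\lr{i-\tfrac12d_\lambda}.
\]
(Over $\C$ this formula is proved in \cite[Sec.~5.2]{Li26}.) Now apply parts (1) and (2) of Theorem~\ref{thm:main}.
\end{proof}

\subsection{Integral coefficients}
Let $\Bbbk=\Z$. Write $\cS_k$ and $H_k\cong\Gv_k$ for the category and the group over a prime field $k$. Base change to $k$ commutes with $\Phi_\mu$, with $\RHom$, with convolution and with $J$.

Pushforward from $\Fp$ commutes with the $\Phi_\mu$, so it is t-exact and conservative. On hearts, the unit of adjunction is $\cF\to\cF/p\cF$. So pushforward identifies $\cS_{\Fp}$ with the objects of $\cS$ killed by $p$.

\textbf{Step 1} (Induced modules lift). By Lemma~\ref{lem:J}, $\cJ_\lambda\otimes\Fp\ge0$ for all $p$. So $\HK^0\cJ_\lambda$ is torsion-free, and its reduction modulo $p$ embeds in $\HK^0(\cJ_\lambda\otimes\Fp)$. Let $\nabla_\lambda$ be the saturation of the image of $\HK^0\cB_\lambda\to\HK^0\cJ_\lambda$. It exists because the $\bF_\mu(\HK^0\cJ_\lambda)$ are finitely generated, by Lemma~\ref{lem:cell}. It is a flat object of $\cS$. By \eqref{eq:triangle} over $\Q$, it has rank $\dim V_\lambda$. Its reduction modulo $p$ is a subobject of $\HK^0(\cJ_\lambda\otimes\Fp)$ which lies in $\cS_{\Fp}$ and has dimension $\dim V_\lambda$. By \eqref{eq:triangle}, this reduction is the induced module.

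\textbf{Step 2} (The group scheme). Let $C\subset\O(H_\Q)$ consist of the matrix coefficients $c_{\xi,v}$, where $\cG\in\cS$ is flat, $v\in\bF(\cG)$ and $\xi\in\bF(\cG)^*$. This is a flat bialgebra over $\Z$. We claim that reduction of coefficients gives an isomorphism $C/pC\cong\O(H_{\Fp})$.

Suppose $c_{\xi,v}=0$. Since $\cS_\Q$ is semisimple, $\cG$ has an endomorphism whose kernel contains $v$ and is annihilated by $\xi$. This kernel is saturated, so the reduced coefficient vanishes as well. Thus the map is well defined.

Suppose the reduced coefficient vanishes. Then $v$ lies in a subobject of $\cG$ on which $\xi$ is divisible by $p$. So $c_{\xi,v}\in pC$, and the map is injective.

The sum of all induced modules is the ring of functions on the base affine space, on which $\Gv$ acts faithfully. So some finite sum of them is faithful. After adding a character, it has trivial determinant, and then its coefficients generate $\O(H_{\Fp})$. By Step 1 the map is surjective. This proves the claim.

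For flat $\cG$, the determinant of its matrix of coefficients vanishes at no point of $\operatorname{Spec}C$, so it is a unit. Hence $C$ is stable under the antipode. Thus $H=\operatorname{Spec}C$ is a flat affine group scheme over $\Z$, whose fibers are connected reductive groups of the same dimension. Such a group scheme is reductive \cite[Thm.~1.5]{PY06}. The grading gives a split maximal torus $\Tv\subset H$, so $H\cong\Gv_\Z$.

\textbf{Step 3} (Flat objects). The functor $\bF$ sends flat objects to $H$-lattices. Given a map of $H$-modules $\bF(\cG)\to\bF(\cG')$, some multiple $m$ of it comes from a morphism $\cG\to\cG'$. By faithfulness, that morphism vanishes modulo $m$, so it is divisible by $m$. Hence $\bF$ is fully faithful on flat objects.

Every $H$-lattice embeds with finite index in $\bF(\cG)$, for a sum $\cG$ of objects $\nabla_\lambda$. Factor the embedding into steps whose cokernels are each killed by a prime. The equivalence over $\Fp$ shows that each step comes from a subobject. So flat objects are equivalent to $H$-lattices.

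\textbf{Step 4} (All objects). Let $A_\pi$ be the generalized Schur algebra of $\Gv_\Z$ for $\pi$ \cite{Do86}. It is free of finite rank and commutes with base change. Its modules are the representations with weights in $W\pi$. By Step 3, $A_\pi=\bF(\mathcal P)$ for a flat $\mathcal P\in\cS_\pi$. For $\cF\in\cS_\pi$, evaluation at $1$ gives a map
\[
\Hom(\mathcal P,\cF)\to\bF(\cF).
\]
It is bijective if $\cF$ is flat or is killed by a prime $p$. In the second case, adjunction gives $\Ext^1(\mathcal P,\cF)=\Ext^1_{\cS_{\Fp}}(\mathcal P/p\mathcal P,\cF)=0$. So $\Ext^1(\mathcal P,-)$ vanishes on all torsion objects of $\cS_\pi$. By the five lemma, evaluation is bijective for torsion $\cF$, and then for all $\cF$.

Thus $\mathcal P$ is a projective generator, and $\cS_\pi$ is the category of finitely generated $A_\pi$-modules. Taking the union over $\pi$ gives $\cS\cong\Rep(\Gv_\Z)$. This equivalence is monoidal on flat objects. Both products are right exact, and every object has a presentation by flat objects. So it is monoidal.

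Finally, $\RHom(\one,\nabla_\lambda)=0$ for $\lambda\ne0$, and $\Z\to\RHom(\one,\one)$ is an isomorphism. Indeed, both statements hold after tensoring with each prime field. The $\nabla_\lambda$ generate $D^b\Rep(\Gv_\Z)$, and lattices are dualizable. The last paragraph of the argument in Section~\ref{subsec:ext} now proves part (3) over $\Z$. This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
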